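\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theoremx}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\A{{\mathbb A}}\def\P{{\mathbb P}}\def\GG{{\mathbb G}}
\def\cO{{\mathcal O}}\def\cH{{\mathcal H}}\def\cY{{\mathcal Y}}
\def\cX{{\mathcal X}}\def\cE{{\mathcal E}}\def\cM{{\mathcal M}}
\def\cQ{{\mathcal Q}}\def\cZ{{\mathcal Z}}
\def\p{{\mathfrak p}}\def\q{{\mathfrak q}}\def\n{{\mathfrak n}}\def\fP{{\mathfrak P}}
\def\bc{{\mathbf c}}\def\bw{{\mathbf w}}\def\bG{{\mathbf G}}\def\bH{{\mathbf H}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Disc}{Disc}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}

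\title{The density of discriminants of sextic extensions of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the $S_6$-sextic extensions of bounded discriminant of an arbitrary number field, with a power-saving error term and with finitely many local conditions. This extends to degree $6$ the number field case of the main theorem of Bhargava, Shankar and Wang, with the constant that they conjectured.
\end{abstract}

\section{Introduction}

The classical asymptotic formulas for the number of degree-$n$ fields with Galois group $S_n$ rest on parametrizations by prehomogeneous vector spaces. Over $\Q$ they are due to Davenport--Heilbronn \cite{DH} for $n=3$ and to Bhargava \cite{B4,B5} for $n=4,5$. Datskovsky--Wright \cite{DW} treated $n\le3$ over other base fields, and Bhargava--Shankar--Wang \cite{BSW} treated $n\le5$ over every global field. The supply of such spaces ends at $n=5$ \cite{WY}. Our aim here is to settle the next degree over every number field.

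Let $F$ be a number field. For an extension $L/F$, write $D_L$ for the norm of its relative discriminant. Let $N_6(F,X)$ be the number of isomorphism classes of sextic extensions with $D_L\le X$ whose normal closure has group $S_6$. Schmidt \cite{Sch} proved $N_6(F,X)\ll X^2$. Over $\Q$, the best published bounds known to us are $X^{7/10}\ll N_6(\Q,X)\ll X^{61/32+\epsilon}$ \cite{BSW3,BSW2}.

\begin{theoremx}\label{main}
Let $F$ be a number field with $r_1$ real and $r_2$ complex places. There is a $\delta=\delta(F)>0$ such that
\[
N_6(F,X)=\frac12\Res_{s=1}\zeta_F(s)\Bigl(\frac{76}{720}\Bigr)^{r_1}\Bigl(\frac1{720}\Bigr)^{r_2}
\prod_\p\Bigl(1+\frac1{N\p^2}+\frac1{N\p^3}-\frac2{N\p^5}-\frac1{N\p^6}\Bigr)X+O_F(X^{1-\delta}).
\]
The number of sextic extensions with $D_L\le X$ and group $A_6$, ${\rm PGL}_2(5)$ or ${\rm PSL}_2(5)$ is $O_F(X^{1-\delta})$.
\end{theoremx}

The main term is the one predicted for $n=6$ in \cite[Conjecture A]{Bmass} and after Theorem 1 of \cite{BSW}.

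We also allow local conditions, with an explicit dependence on them. For each place $v$, let $\Sigma_v$ be a set of isomorphism classes of \'etale sextic $F_v$-algebras. Put
\[
m_\p(\Sigma_\p)=\frac{N\p-1}{N\p}\sum_{K\in\Sigma_\p}\frac{|\Disc K|_\p}{\#\Aut K},\qquad
m_v(\Sigma_v)=\sum_{K\in\Sigma_v}\frac1{\#\Aut K}\quad(v\mid\infty).
\]
Let $N_{6,\Sigma}(F,X)$ count the fields in $N_6(F,X)$ with $L\otimes F_v\in\Sigma_v$ for all $v$.

\begin{theoremx}\label{local}
Suppose that $\Sigma_\p$ contains every algebra unless $\p$ divides the ideal $\n$. Then
\[
N_{6,\Sigma}(F,X)=\frac12\Res_{s=1}\zeta_F(s)\prod_vm_v(\Sigma_v)\cdot X+O_F(N\n\cdot X^{1-\delta}).
\]
\end{theoremx}

The equidistribution theorems of \cite{BSW} extend as well.

\begin{theoremx}\label{equi}
Let $\Sigma$ be as in Theorem \ref{local}, with every $\Sigma_v$ nonempty. The Steinitz classes of the fields counted there are equidistributed in the class group of $F$. Among those fields that are unramified at a given $\p\nmid\n$, each conjugacy class of $S_6$ occurs as the Artin symbol at $\p$ with frequency proportional to its size.
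\end{theoremx}

These results fall short of the full conjecture of \cite{BSW}: we treat neither $n\ge7$ nor function fields. (For ${\mathbb F}_q(t)$ with $q$ large, see \cite{LL}.) We also do not allow infinitely many local conditions, such as squarefree discriminant, and we have not computed $\delta$.

\medskip
\noindent{\bf Methods.} We count a field together with a short functional $\xi$ on $\cO_L/\cO_F$. Such a pair gives a quaternary quadratic form $Q$, and the rings giving a fixed $Q$ are the points of the cone of pure spinors for $\Spin_{10}$. The relevant forms number about $X$, so a given form carries too few spinors for a lattice point count. We replace that count by the equidistribution of $\Spin(Q)$ in $\Spin_{10}$, using the effective theorem of Einsiedler--Margulis--Venkatesh \cite{EMV}.

This leaves the fields in a cusp. Through each of them pass lines of the spinor cone containing many rings of comparable discriminant. We choose the lines so that many of these rings are nonmaximal, and hence lie in fields of smaller discriminant. We then show that a given field contains very few orders arising in this way. This descent bounds the cusp with a power saving.

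Several ingredients have precedents. The equations of the spinor variety were found by Ranestad--Schreyer \cite{RS} in their study of length-six schemes apolar to a quadric. The relation between six-pointed curves of genus one and the Grassmannian ${\rm Gr}(2,5)$ appears in Lekili--Polishchuk \cite{LP}. Weighting fields by their short elements underlies the heuristic of Shankar--Tsimerman \cite{ST}, and equidistribution of spin groups was applied to integral quadratic forms by Ellenberg--Venkatesh \cite{EV}. Our evaluation of the constant by Tamagawa numbers follows \cite{BSW}.

Section \ref{sec:prelim} fixes notation. Section \ref{sec:param} gives the parametrization, and Section \ref{sec:vol} computes the local volumes. We bound the cusp in Section \ref{sec:cusp} and count in the main body in Section \ref{sec:body}. Section \ref{sec:proof} sieves to maximal orders and proves the theorems. The appendix adapts \cite{EMV} to varying level.

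\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

Let $\cO$, $\A$ and $d_F$ be the ring of integers, adele ring and absolute discriminant of $F$. Absolute values satisfy the product formula, and $[G]=G(F)\backslash G(\A)$. The letter $\kappa$ denotes a positive constant that may change from line to line.

We fix a finite set $S$ of places, depending only on $F$, which contains the infinite places and all primes of small norm. We take it so large that $\cO_S$ is a PID, and that the finitely many constructions made below over $\Q$ spread out over $\cO_S$.

A sextic field is \emph{primitive} if it has no intermediate field over $F$. Its group is then one of the four in Theorem \ref{main}. In particular the group is $2$-transitive, and the field has no nontrivial automorphism.

\subsection{Reduction theory}

A \emph{normed space} is a finite-dimensional $F$-vector space $\Lambda$ with, for each $v$, the sup norm attached to a basis of $\Lambda\otimes F_v$; for almost all $v$ this is one fixed $F$-basis. At places of $S$, norms will matter only up to bounded factors. Put $H(x)=\prod_v\|x\|_v$, and let $H(\Lambda)$ be the height of $\det\Lambda$. Let $n_v=[F_v:\R]/[F:\Q]$ for $v\mid\infty$, and $n_v=0$ otherwise.

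By reduction theory \cite{Sp}, the $\cO_S$-lattice of $\Lambda$ has a \emph{reduced basis} $x_i$. This means that there are \emph{minima} $\mu_1\le\mu_2\le\cdots$ with $\|\sum a_ix_i\|_v\asymp\max_i|a_i|_v\mu_i^{n_v}$ for $v\in S$. Thus $\prod\mu_i\asymp H(\Lambda)$.

If $\Lambda$ has a full flag whose graded pieces have heights $h_i$, then counting in successive quotients gives
\begin{equation}\label{count}
\#\{x \text{ integral outside } S:\ \|x\|_v\ll B^{n_v}\text{ for }v\in S\}\ll\prod_i\max(1,B/h_i).
\end{equation}
The same bound holds for the number of points of $\P(\Lambda)$ of height $O(B)$, since each has such a representative.

\subsection{Two lemmas on specializations}

The \emph{box of size $B$} is $\{y\in\cO:|y|_v\le B^{n_v}\text{ for }v\mid\infty\}$. In this subsection $y=(y_1,\dots,y_n)$ runs over a product of boxes with sizes between $B$ and $X^{O(1)}$. All polynomials have bounded degree and coefficients of height $X^{O(1)}$.

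\begin{lemma}\label{hit}
Let $P\in F[y,a]$ have positive degree in $a$. The following hold for all but a proportion $O(X^\epsilon B^{-1/2})$ of the $y$.
\begin{itemize}
\item[\rm(a)] If $n=1$ and $P$ is irreducible, then $P(y,\cdot)$ has the same Galois group as $P$.
\item[\rm(b)] If $P$ is absolutely irreducible, then $P(y,\cdot)$ is irreducible of the same degree in $a$.
\end{itemize}
\end{lemma}

\begin{proof}
For $n=1$, Paredes--Sasyk \cite[Theorems 1.1 and 1.3]{PS} bound the number of exceptions in a box of size $B$ by $O(B^{1/2}\log^6X)$. For general $n$, the theorems of Bertini and Noether show that $P$ remains absolutely irreducible over all lines of $y$-space outside a hypersurface of bounded degree in the space of lines. Choose a direction of bounded height whose general line is good, and cover the boxes by segments of size $B$ in that direction.
\end{proof}

The second lemma is the geometric sieve (cf.\ \cite{Bsieve}), with uniformity in the equations.

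\begin{lemma}\label{sieve}
Let $\cZ$ be a closed subscheme of affine $n$-space over $\cO_S$, all of whose fibers have codimension at least $2$. If $z\le B^{1/4}$, the proportion of $y$ lying on $\cZ$ modulo some squarefree ideal of norm greater than $z$ is $O(X^\epsilon/z)$.
\end{lemma}

\begin{proof}
Ideals of norm in $(z,z^2]$ are handled by counting residue classes, so it remains to treat primes of norm greater than $z$. By induction on $n$, we may ignore the case where all equations of $\cZ$ vanish identically in $y_n$ modulo the prime. Elimination gives a nonzero $f(y_1,\dots,y_{n-1})$ vanishing on $\cZ$. Its zeros are negligible. A nonzero value of $f$ has $O(\log X)$ prime factors, and each allows $O(1)$ classes for $y_n$.
\end{proof}

By M\"obius inversion, when $B\ge X^\kappa$ we may therefore impose avoidance of $\cZ$ modulo all primes in a lattice point count, with a power-saving error.

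\section{Parametrization of sextic rings}\label{sec:param}

Let $G$ be the split group $\Spin_{10}$, acting on the half-spin representation $\cH_0=\wedge^0W_0\oplus\wedge^2W_0\oplus\wedge^4W_0$, where $\dim W_0=5$. Put $\widetilde G=\GG_m\cdot G$. We recall some standard facts about the cone $Y_0$ of pure spinors (see \cite{Ch}).

The cone is irreducible of dimension $11$ and is cut out by ten quadrics. We have $Y_0\setminus0=G/(\SL_5\ltimes\GG_a^{10})$, and the invariant volume form is homogeneous of degree $8$. A \emph{line} is a two-dimensional subspace contained in the cone; $G$ is transitive on lines. The tangent space at $s_0=1$ is $\wedge^0W_0\oplus\wedge^2W_0$, and the lines through $s_0$ correspond to the Pl\"ucker cone of decomposable vectors in $\wedge^2W_0$.

The stabilizer of $s_0$ in $\widetilde G$ is $\widetilde P=(\GL_5/\mu_2)\ltimes\GG_a^{10}$. It is the full group of automorphisms of the tangent space that preserve $s_0$ and the Pl\"ucker cone. Since $\GL_5/\mu_2$ is an extension of $\GG_m$ by $\SL_5$, torsors under it or under $\widetilde P$ are trivial over a PID.

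\subsection{Marked rings and pure spinors}

Base rings $A$ are algebras over $\Q$ or $\cO_S$. Let $R$ be a commutative $A$-algebra that is free of rank $6$, and let $E=R/A$. A \emph{marking} is a linear surjection $\xi:E\to A$. Put $\langle x,y\rangle=\xi(xy)$. The vector $1$ is isotropic, so $V=\ker\xi=1^\perp/1$ carries a quaternary form $Q(x)=\langle x,x\rangle$. Over a local ring, the \emph{corank} of $Q$ is its corank over the residue field.

Choose $\omega\in R$ with $\xi(\omega)=1$ and $\xi(\omega^2)=0$, and identify $V$ with $\{1,\omega\}^\perp$. Let $\bc(x,y)$ be the $V$-component of $xy$ for $x,y\in V$. Then $C(x,y,z)=\langle\bc(x,y),z\rangle=\xi(xyz)$ is symmetric. Changing $\omega$ changes $\bc$ by
\[
\langle x,u\rangle y+\langle y,u\rangle x+\langle x,y\rangle u\qquad(u\in V).
\]
Let $\cH_Q$ be the module of maps $\bc:\Sym^2V\to V$ with $C$ symmetric, modulo these changes. The class $s\in\cH_Q$ of $\bc$ is the \emph{spinor} of $(R,\xi)$. Neither $\cH_Q$ nor $s$ changes when $\xi$ is scaled.

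\begin{proposition}\label{param}
Let $A$ be a local domain, and let $Q$ have corank at most $1$ and $\det Q\neq0$. There is a cone $Y_Q\subset\cH_Q$ with $(\cH_Q,Y_Q)\cong(\cH_0,Y_0)$, such that taking spinors is a bijection from the isomorphism classes of marked rings with the given $(V,Q)$ to $Y_Q(A)$. The multiplication table is polynomial in $\bc$.
\end{proposition}

\begin{proof}
Take an orthogonal basis $e_i$ with $Q(e_i)=q_i$, where $q_2,q_3,q_4$ are units. Every $C_{1jk}$ is divisible by $q_1$. For $\{i,j,k,l\}=\{1,2,3,4\}$, write
\begin{equation}\label{coords}
C_{iij}=q_iq_jb_{ij},\qquad C_{ijk}=q_iq_jq_kd_l,\qquad C_{jjj}=q_j\Bigl(a_j+q_j\sum_{i\ne j}b_{ij}\Bigr).
\end{equation}
These are free coordinates for $\bc$. A change of $\omega$ fixes $a_j$ and $d_j$, and adds an arbitrary $t_j$ to each $b_{ij}$. Let $\sigma$ run over $(12)(34),(13)(24),(14)(23)$, put $\beta_j^\sigma=b_{\sigma(j)j}$, and regard $\beta_j$ as an element of $A^3/(1,1,1)$. Then $a,d,\beta$ are $16$ coordinates on $\cH_Q$. Write $\beta\wedge\beta'=\det(\beta,\beta',(1,1,1))$.

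Put $t(x,y,z)=\xi(xyz)$ and $[xy|zw]=\sum_rt(x,y,e_r)t(z,w,e_r)/q_r$. For all $x,y,z,w\in R$,
\begin{align}
xy&=t(\omega,x,y)+\langle x,y\rangle\omega+\textstyle\sum_rq_r^{-1}t(e_r,x,y)e_r,\label{mult}\\
\langle xy,zw\rangle&=[xy|zw]+\langle x,y\rangle t(\omega,z,w)+\langle z,w\rangle t(\omega,x,y).\label{assoc}
\end{align}
Abbreviate $e_i$ to $i$, and put $K_{ij}=([ii|jj]-[ij|ij])/q_iq_j$. Substituting \eqref{coords}, we find for $\sigma=(12)(34)$ that
\begin{gather*}
\frac{[12|34]}{q_1q_2q_3q_4}=\sum_jd_j\beta_j^\sigma,\qquad
K_{12}+K_{34}=\sum_ja_j\beta_j^\sigma+(\text{terms symmetric in }1,2,3,4),\\
\frac{[11|23]-[12|13]}{q_1q_2q_3}-\frac{[44|23]-[42|43]}{q_4q_2q_3}=a_1d_4-a_4d_1-\beta_2\wedge\beta_3.
\end{gather*}
Associativity makes \eqref{assoc} symmetric in its four arguments. Hence the first two expressions do not depend on the pairing $\sigma$, and the third vanishes:
\begin{equation}\label{ten}
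\sum_jd_j\beta_j=\sum_ja_j\beta_j=0,\qquad a_id_j-a_jd_i=\beta_k\wedge\beta_l\quad\text{for $(ijkl)$ even}.
\end{equation}
These ten equations define $Y_Q$. Invariantly, they say that the curvature tensor $[xy|zw]-[xz|yw]$ on $V$ has zero Weyl component.

Under $\SL_4\times\SL_2\times\SL_2$ we have $\cH_0=(4,2,1)\oplus(4^*,1,2)$. Its ten quadrics are the four contractions of the two summands, and six equations making their $2\times2$ minors proportional. After rescaling $a$, these are \eqref{ten}.

Next, if $k\ne1$ and $x,y\perp e_k$, then $\langle xy,e_k^2\rangle=\langle xe_k,ye_k\rangle$ reads
\[
q_kt(\omega,x,y)+\langle x,y\rangle t(\omega,e_k,e_k)=[xk|yk]-[xy|kk].
\]
The cases $x=y\in\{e_2,e_3,e_4\}$ determine the three values $t(\omega,e_k,e_k)$. The same identity then determines in turn all $t(\omega,e_i,e_j)$, all $t(\omega,\omega,e_i)$, and $t(\omega,\omega,\omega)$. The resulting formulas are polynomial in the coordinates \eqref{coords} and in $q_1$, and every value of $t$ involving $e_1$ is divisible by $q_1$. So \eqref{mult} is an integral multiplication table determined by $\bc$.

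It remains to show that this table is associative on $Y_Q$. It suffices to check this over $\C$ with $Q$ nondegenerate. The markings of $\C^6$, together with an isometry of $\ker\xi$ with $(V,Q)$, form a family of dimension $5+6$. By the uniqueness just proved, it maps finite-to-one to $Y_Q$. Its image is therefore dense, and associativity follows.
\end{proof}

Let $\cQ$ be the variety of symmetric $4\times4$ matrices of corank at most $1$. The proposition, applied to its local rings, gives a smooth variety $\cY=\{(Q,s):s\in Y_Q\setminus0\}$ of dimension $21$ over $\cQ$, carrying a family of marked rings. The group $\GL_4$ acts on the right by change of basis of $V$. Let $\Delta(Q,s)$ be the discriminant of $1,e_1,\dots,e_4,\omega$, so that $\Delta(yg)=\det(g)^2\Delta(y)$. Replacing $(e_i,\omega,\xi)$ by $(te_i,t^2\omega,t^{-2}\xi)$ fixes $Q$ and multiplies $s$ by $t$. Hence $\Delta$ has degree $12$ in $s$.

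\subsection{The tangent space}

Suppose $R=A[z]$ is monogenic. Then $s\ne0$ at every point, since $s=0$ forces $(V\oplus A\omega)^3=0$. Also $R$ has a marking with $Q$ unimodular, namely the coefficient of $z^5$.

In $R\otimes R$, put $\partial y=y\otimes1-1\otimes y$. The annihilator of $\partial z$ is a direct summand of rank $6$ consisting of symmetric tensors. Let $\widetilde T$ be the quotient of the symmetric tensors by it, and write its elements formally as $\gamma=h/\partial z$. This module has rank $15$ and does not depend on $z$.

The alternating tensors map to $\widetilde T$. This map is an isomorphism when $R$ is \'etale, so for $R=A^6$ we regard $\gamma$ as a skew matrix $(\gamma_{ij})$. In general its determinant is therefore a constant times a power of $\Disc R$. The example $A[\sqrt d]\times A^4$ shows that the exponent is $1$.

\begin{lemma}\label{tangent}
For every marking there is a natural linear map $\gamma\mapsto\bc_\gamma$. Write $s_\gamma$ for the class of $\bc_\gamma$. Then $\bc_{\partial\omega}=\bc$ and $s_{\partial y}=\xi(y)s$. For $R=A^6$, the cubic form of $\bc_\gamma$ and the derivative of $\log\Delta$ at $s$ along $s_\gamma$ are, respectively,
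\begin{equation}\label{Cgamma}
C_\gamma(x)=\sum_{i,j}\xi_i\xi_j\gamma_{ij}(3x_i^2x_j-x_i^3)\qquad\text{and}\qquad-2\sum_{i,j}\gamma_{ij}\xi_j .
\end{equation}
The module $T=\widetilde T/\partial E$ is locally free of rank $10$. If $Q$ has corank at most $1$, then $\gamma\mapsto s_\gamma$ identifies $T$ with the tangent space of $Y_Q$ at $s$, modulo $s$.
\end{lemma}

\begin{proof}
The operator $\mathsf h(x)=(1\otimes\xi)(h\cdot1\otimes x)$ is self-adjoint. Over $A[\varepsilon]$, the operator $z+\varepsilon\mathsf h$ has cyclic vector $1$. It therefore defines a ring structure on $R[\varepsilon]$ with the same bilinear form. Let $\bc+\varepsilon\bc_\gamma$ be its $\bc$.

For $R=A^6$, put $(\Gamma x)_i=\sum_j\gamma_{ij}\xi_jx_j$. Then $\mathsf h-[z,\Gamma]$ is diagonal. So $x\mapsto(x+\varepsilon\Gamma x)/(1+\varepsilon\Gamma1)$ is an isomorphism from the new ring to $A[\varepsilon]^6$, marked by $(1+\varepsilon\Gamma1)^2\xi$. This gives \eqref{Cgamma}. In particular $C_{\partial y}(x)=\xi(y)C(x)-3\xi(xy)Q(x)$, and the stated identities follow for all $R$ by density.

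Suppose the corank is at most $1$. A tangent vector gives a deformation of $R$ with the same form, hence a self-adjoint deformation of $z$. In an orthogonal basis one sees that every self-adjoint operator is some $\mathsf h$ plus a scalar. Thus $\gamma\mapsto s_\gamma$ is onto the tangent space. Finally, $\partial$ is injective on $E$ at each geometric point, because for $y\ne0$ there is a nondegenerate marking with $\xi(y)\neq0$. Comparing ranks finishes the proof.
\end{proof}

\subsection{Lines and curves of genus one}

Let $\cE$ be a reduced connected projective curve over $\C$ whose dualizing sheaf is generated by a form $\nu$. Let $D=p_1+\dots+p_6$ consist of distinct smooth points and meet every component. For $\eta\in\C^6$ with $\sum\eta_i=0$, choose $\phi_\eta\in H^0(\cO_{\cE}(D))$, linearly in $\eta$, with $\Res_{p_i}\phi_\eta\nu=\eta_i$. In a local parameter $u$ at $p_i$ with $du=\nu$, we have
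\[
\phi_\eta=\eta_i/u+\textstyle\sum_j\gamma_{ij}\eta_j+O(u).
\]
The residue theorem for $\phi_\eta^2\nu$ shows that $\gamma$ may be taken skew.

\begin{lemma}\label{curve}
Let $\xi$ be a marking of $\C^6$ with all $\xi_i\ne0$. The fiber of $\tau=1/\phi_\xi$ over $t$ has spinor $s+ts_\gamma$, and every line through $s$ arises in this way. Consequently the Pl\"ucker cone in $T$ does not depend on $\xi$.
\end{lemma}

\begin{proof}
Mark the fiber by $\xi_t(f)=\sum_{\tau=t}\Res f\nu/(\tau-t)$. Extend $x\in1^\perp$ to the function $\tau\phi_{\xi x}$. For general $t$, the residue theorem gives
\[
\xi_t\bigl((\tau\phi_{\xi x})^k\bigr)=t^{k-1}\sum_i\Res_{p_i}\phi_{\xi x}^k\Bigl(\frac\tau t+\frac{\tau^2}{t^2}+\cdots\Bigr)\nu .
\]
For $k=0,1,2,3$ this equals $0$, $0$, $Q(x)$ and $C(x)+tC_\gamma(x)$.

Conversely, by homogeneity the rings with spinors $s+ts'$ on a line form a sheaf of algebras $\cO_{\P^1}\oplus V(-1)\oplus\cO_{\P^1}(-2)$. The marking makes it self-dual with values in $\cO_{\P^1}(-2)$. Its spectrum is thus a curve $\cE$ as above, with $\nu=\xi\,dt$, $\phi_\xi=1/t$ and $\phi_{\xi x}=x/t$.
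\end{proof}

By density, and by the existence of unimodular markings, every monogenic $R$ has a well-defined Pl\"ucker cone in $T$. Over a PID we may write $T=\wedge^2W$ compatibly with this cone.

\begin{lemma}\label{factor}
Let $L/F$ be primitive. Let $\xi_i$ and $\bw_i$ be bases of $E^*$ and $W$. Consider either of the following families, with $\gamma$ lifted to $\widetilde T$ by a fixed linear section:
\begin{itemize}
\item[\rm(A)] $\xi=\xi_2+y\xi_1$ and $\gamma=\bw_1\wedge\bw_2$;
\item[\rm(B)] $\xi=\xi_1$ and $\gamma=(\bw_4+\sum_{i\le3}y_{i4}\bw_i)\wedge(\bw_5+\sum_{i\le3}y_{i5}\bw_i)$.
\end{itemize}
Then $\Delta(as+s_\gamma)/\Delta(s)\in F(y)[a]$ has an absolutely irreducible factor $\Delta_1\in F[y,a]$ that has multiplicity one and degree at least $2$ in $a$.
\end{lemma}

\begin{proof}
(A) The line for $(\xi_1,\gamma)$ gives a curve $\cE$ over $F$. Its geometric components partition $D$, so there are one or six of them. Suppose there are six. Then $H^0(\cO_{\cE}(D))$ maps them isomorphically to lines spanning $\P^5$. By connectedness and $2$-transitivity these meet pairwise, so they are concurrent. On each component $\nu$ then has a single double pole, at the common point. Hence $\phi_\eta=\eta_i/u$ on the $i$th component, up to one common constant. This gives $\gamma=0$ in $T$, a contradiction.

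So $\cE$ is geometrically integral. The six conjugates of $\xi_2/\xi_1\in L\setminus F$ are distinct. Therefore $(\phi_{\xi_1},\phi_{\xi_2})$ maps $\cE$ birationally onto a plane sextic transverse to the line at infinity. Let $\Delta_1$ express that $\phi_{\xi_2}+y\phi_{\xi_1}=a$ is a tangent line. It defines the dual curve, which is geometrically integral and is not a line. By transversality its degree in $a$ is its full degree. A general tangent is simple, has one point of contact and avoids the singularities, so the multiplicity is one.

(B) Smooth triples $(\cE,\nu,D)$ depend on seven parameters, and each is recovered from its $\gamma$ by Lemma \ref{curve}. So they are dense in the Pl\"ucker cone. For these, $\phi_\xi(u)=\sum\xi_j\zeta(u-p_j)$ up to a constant, in Weierstrass's notation. Translate a critical point to $0$. The condition becomes $\sum\xi_j\wp(p_j)=0$. This hypersurface in $\cE^6$ is irreducible: it is obtained from a hyperplane by adjoining the six square roots $\wp'(p_j)$, whose branch divisors are distinct. Thus the critical points form one irreducible family.

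Changing the sign of one $p_j$ shows that $\sum\xi_j\wp'(p_j)$ does not vanish identically, so general critical points are simple. Suppose two of them, $u\ne u'$, always had the same critical value. Differentiating in $p_j$ would give $\wp(u-p_j)=\wp(u'-p_j)$, that is, $2p_j=u+u'$. This cannot hold for six distinct points. Hence the whole polynomial of degree $12$ is absolutely irreducible.
\end{proof}

\subsection{Integral structures}

Let $\p\notin S$. Call a marked ring over $\cO_\p$ \emph{admissible} if $\det Q\ne0$ and either $R$ is monogenic or $(Q,s)\in\cY(\cO_\p)$. Maximal orders are monogenic because $N\p$ is large. So the definition includes maximal orders with markings of any corank.

\begin{proposition}\label{lattice}
To each admissible $(R,\xi)$ one can attach a lattice in the spinor space over $F_\p$, with the following properties.
\begin{itemize}
\item[\rm(a)] With its cone, it is isomorphic to $\cH_0(\cO_\p)$, and $s$ is primitive in it. If the corank is at most $1$, it is $\cH_Q$.
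\item[\rm(b)] If $R$ is monogenic, its tangent lattice at $s$ is the image of $\widetilde T$.
\item[\rm(c)] Suppose $R$ is monogenic and $b$ is a lattice vector on a line through $s$. For $j\in\cO_\p$ outside $O(1)$ nonzero classes modulo $\p$, the vector $s+jb$ is the spinor of a monogenic ring having the same $(V,Q)$ and the same lattice.
\item[\rm(d)] Suppose $R$ has index $I$ in a maximal order. Then $\|\xi\|\,\|\gamma\|\le I^{O(1)}\|s_\gamma\bmod s\|$, where the norms on the left come from $E^*$ and $T$ of the maximal order. Equality holds if $I=1$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\cX$ be the smooth variety of triples $(f,\xi,\omega)$, where $f$ is a monic sextic and $\xi$ marks $A[z]/f$. Write $\xi$ as the residue against $g\,dz/f$ with $\deg g\le4$. The corank is $\deg\gcd(f,g)$. So the locus $\cX_1$ of corank at most $1$ has complement of codimension $2$.

On all of $\cX$ we have the bundle $\widetilde T/\partial V$ of rank $11$, its section $\partial\omega$, and the Pl\"ucker cone in the quotient $T$. These data form a $\widetilde P$-torsor. Let $\cH$ be the associated bundle with fiber $\cH_0$. By Lemma \ref{tangent} it equals $\cH_Q$ over $\cX_1$. For monogenic $R$ we take the fiber of $\cH$, which does not depend on $z$ or $\omega$. Otherwise we take $\cH_Q$. This gives (a) and (b).

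Let $\cX'\to\cX$ be the bundle of $\gamma\in\widetilde T$ lying over the Pl\"ucker cone. It is a normal variety. Over $\cX_1$, Proposition \ref{param} attaches to $\bc_\gamma$ a ring structure $R_\gamma$ on $A\oplus V\oplus A\omega$. By Hartogs's theorem its structure constants extend to $\cX'$, and $R_{\partial\omega}=R$. Where $R_\gamma$ is monogenic we have two bundles $\cH$, attached to $R$ and to $R_\gamma$. They agree outside codimension $2$, hence everywhere.

Now write $b=s_\gamma$. The condition that $z$ generates $R_{\partial\omega+j\gamma}$ is the nonvanishing modulo $\p$ of a polynomial in $j$ of bounded degree, and it holds at $j=0$. This proves (c).

For $I=1$, (d) follows from (b). If $I>1$, then $|\Disc R|_\p^{-1}\le I^7$ by tameness. On both $\cX$ and $\cY$, the isomorphism between $\wedge^2E$ and the tangent space modulo $s$ is defined away from $\Delta=0$. It and its inverse have poles of bounded order there. Since $\wedge^2E$ lies in $T$ of the maximal order and $\|\xi\|\le I$, we obtain (d).
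\end{proof}

For $v\in S$ there are finitely many \'etale sextic $F_v$-algebras. Fix a generator of each, fix norms on their $E$ and $T$, and scale $\xi$ to have norm $\asymp1$. The resulting points of $\cX(F_v)$ can be taken in a compact set. A continuous norm on $\cH$ therefore satisfies the analogues of (a), (b) and (d) up to bounded factors. It also satisfies (c) once $\|jb\|_v$ is below a fixed constant, because $R_{\partial\omega+j\gamma}$ is then close to $R$.

Consequently, let $R$ be an $\cO_S$-order in a sextic field, and let $\xi\ne0$ be admissible at every $\p\notin S$ after local scaling. Then $E$, $V$ and $\cH_Q$ are normed spaces, and $H(s)\asymp1$.

\section{Computing the local volumes}\label{sec:vol}

\subsection{Jacobian change of variable}

The invariant volume forms on the fibers of $\cY\to\cQ$ make up a line bundle on $\cQ$, which is trivial. Multiplying a generator by $dQ$ gives a nowhere vanishing top form $\Omega$ on $\cY$.

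Let $L$ be an \'etale sextic $F_v$-algebra with a basis $1,x_1,\dots,x_5$ of discriminant $d$. Put $|d\xi|=|d|_v^{-1/2}\prod_id\xi(x_i)$, which does not depend on the basis. Let $|dg|$ be the measure of the standard invariant form on $\GL_4$. Let $y_{L,\xi}\in\cY(F_v)$ be a point representing $(L,\xi)$.

\begin{proposition}\label{jac}
We have $g^*\Omega=\det(g)^3\Omega$. After scaling $\Omega$ by a rational number, for every $v$ and every integrable $\varphi$,
\[
\int_{\cY(F_v)}\varphi\,|\Delta|_v^{-3/2}|\Omega|_v=\sum_L\frac1{\#\Aut L}\int_{E^*}\int_{\GL_4(F_v)}\varphi(y_{L,\xi}\,g)\,|dg|\,|d\xi| .
\]
\end{proposition}

\begin{proof}
Consider the markings of the split algebra with at most one zero coordinate, together with a basis of $\ker\xi$. This variety is the $S_6$-torsor of splittings over $\{\Delta\ne0\}\subset\cY$. It is also a $\GL_4$-torsor over the complement of a codimension $2$ subset of affine $5$-space. Its units are thus constants times powers of $\Delta^{1/2}$, and $\Omega$ pulls back to a constant times $\Delta^{k/2}d\xi\,dg$. Scaling $s$ by $t$ gives $t^8=t^{6k-10}$, so $k=3$. The integral formula follows by summing over the twists of the $S_6$-torsor.
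\end{proof}

\subsection{The number of orders}

Call an order \emph{admissible} if it has an admissible marking locally at each $\p\notin S$.

\begin{lemma}\label{orders}
There is a $\kappa_1>0$ such that a sextic field $L$ has $O(D_L^\epsilon I^{2-\kappa_1})$ admissible $\cO_S$-orders of index at most $I$. The nonmaximal rings have measure $O(N\p^{-2})$ in $\cY(\cO_\p)$.
\end{lemma}

\begin{proof}
Work at $\p$. Put $q=N\p$ and $|\Disc L_\p|_\p=q^{-d}$, so that $d\le5$. For $k\ge1$, let $\sigma_k$ be $q^{-2k}$ times the number of admissible orders of index $q^k$.

For such an order $R$, the markings giving points of $\cY(\cO_\p)$ form a nonempty open set of bounded degree modulo $\p$. They are thus a positive proportion of all markings. By Proposition \ref{jac}, the points with ring $R$ have measure $\asymp|\Disc R|_\p=q^{-d-2k}$. Each $Y_Q\setminus0$ is covered by open subsets of affine spaces, and on these $\Delta$ is a polynomial of bounded degree that is nonzero modulo $\p$. Hence $\{|\Delta|_\p\le q^{-2k}\}$ has measure $O(q^{-\kappa k})$, and $\sigma_k\ll q^{5-\kappa k}$.

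The generators of a monogenic order of index $q^k$ have measure $\gg q^{-k}$ in the maximal order. The non-generators of the maximal order have measure $O(1/q)$. So monogenic orders contribute $O(q^{-2})$ to $\sum_k\sigma_k$.

The reduction of any other order is geometrically non-monogenic and has at most $\min(4,6-d)$ geometric points. By Mazzola \cite{Maz}, every local $\C$-algebra of dimension $n\le7$ is a degeneration of $\C[x]/x^n$, whose automorphism group has dimension $n-1$. So the algebras in question lie in the boundaries of orbits of codimension at least $\max(2,d)$. They therefore have codimension at least $\max(3,d+1)$ in $\cY$, and contribute $O(q^{d-\max(3,d+1)})$ to $\sum_k\sigma_k$.

Thus $\sum_k\sigma_k\ll q^{-2}$ if $d\le1$, and $\sum_k\sigma_k\ll q^{-1}$ always. This gives the second assertion. Interpolating with $\sigma_k\ll q^{5-\kappa k}$, for small $\kappa_1$ the sum $\sum_kq^{\kappa_1k}\sigma_k$ is $O(q^{-3/2})$ if $d\le1$ and $O(q^{-1/2})$ always. The first assertion follows from the Euler product.
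\end{proof}

\subsection{The test functions}\label{test}

Let $dg_\p=(1-1/N\p)^{-1}|dg|$ at finite places, and $dg_v=|dg|$ at infinite places. For a function $\varphi_v$ on $\cY(F_v)$, put $\Phi_v(L,\xi)=\int\varphi_v(y_{L,\xi}\,g)\,dg_v$. Say that $\varphi_v$ is \emph{normalized at $L$} if $\int\Phi_v(L,\xi)|d\xi|$ equals $|\Disc L|_v^{-1/2}$ for finite $v$, or $1$ for infinite $v$.

For $\p\notin S$, let $\varphi_\p$ be supported on the maximal rings in $\cY(\cO_\p)$, depend only on their isomorphism class, and be normalized at every $L$. The markings of corank at least $2$ have codimension $2$. So $\varphi_\p=1+O(N\p^{-2})$ on its support. This function is defined modulo $\p^2$.

For $v\in S$, fix one algebra $L_v$. Choose a smooth compactly supported $\varphi_v\ge0$, normalized at $L_v$, on the set where the algebra is $L_v$ and $\det Q\ne0$. For finite $v$, we require that $|\Delta|_v=|\Disc L_v|_v$ on the support, and that $\varphi_v$ is invariant under scaling $s$ by units. For real $v$, we require that $Q$ has signature $(2,2)$. This is possible because $L_v$ has an even number of real factors.

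By Proposition \ref{jac}, the part of $\int\varphi_v|\Omega|_v$ coming from an algebra $L$ in the support is $m_v(\{L\})$ for finite $v$. For infinite $v$ the same holds for $\int\varphi_v|\Delta|_v^{-3/2}|\Omega|_v$.

\section{The number of fields in the cusp is negligible}\label{sec:cusp}

Fix a small $\eta>0$. Let $L$ be primitive with $X/2\le D_L\le3X$. Its maximal order gives normed spaces $E$ and $T=\wedge^2W$. We have $H(E)\asymp X^{1/2}$ and $H(T)\asymp H(\wedge^2E)/X\asymp X$. Let $\xi_i$ and $\bw_i$ be reduced bases of $E^*$ and $W$, with minima $u_i$ and $w_i$. Then $u_1\ll X^{-1/10}$ and $w_1w_2\ll X^{1/10}$.

We say that $L$ lies \emph{in the cusp} if $u_1w_1w_2<X^{-\eta/10}$. Outside the cusp we have
\begin{equation}\label{balanced}
u_5\ll X^{-1/10+2\eta/5},\qquad w_1w_2\gg X^{1/10-\eta/10}.
\end{equation}
Let $\vartheta\ge1$ be the least number such that there are $O(X^{\vartheta+\epsilon})$ primitive fields with $D_L\le X$. It is finite by \cite{Sch}, and we will see in Section \ref{sec:proof} that $\vartheta=1$.

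\begin{theorem}\label{cusp}
The number of fields in the cusp is $O(X^{\vartheta-\kappa})$, where $\kappa>0$ depends on $\eta$.
\end{theorem}

At a cost of $X^\epsilon$, we fix all the $u_i$ and $w_i$ up to factors of $2$. Let $\mathcal N$ be the number of fields that remain. Let $k$ be a large constant and put $P=B^k$. Here $B$ is a fixed power of $X$ whose exponent is positive and sufficiently small in terms of $k$ and $\eta$. The exponents in expressions $B^{O(1)}$ will not depend on $k$.

\subsection{Choosing lines}

Since $\prod u_i\prod w_i^2\asymp1$, we have
\[
(u_2w_1w_2)^4(u_1w_4w_5)^2\le u_1w_1w_2\prod_iu_i\prod_iw_i^2\ll X^{-\eta/10}.
\]
So one of $u_2w_1w_2$ and $u_1w_4w_5$ is $O(X^{-\eta/60})$. In the first case we use family (A) of Lemma \ref{factor}, with $y$ in the box of size $B^2u_2/u_1$, and we put $M=u_2/u_1$. In the second case we use family (B), with $y_{ij}$ in the box of size $B^2w_j/w_i$, and we put $M=\prod_{i\le3<j}w_j/w_i$.

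In either case there are $\gg M$ values of $y$. The substitution defining the family is a unipotent automorphism of $E^*$ or $W$ that distorts norms by $B^{O(1)}$. By Proposition \ref{lattice}(d), the line $\Lambda=\langle s,s_\gamma\rangle$ satisfies
\begin{equation}\label{room}
H(\Lambda)\asymp H(\xi)H(\gamma)\ll X^{-\eta/70}.
\end{equation}
Let $b$ be the first vector of a reduced basis of $\Lambda$. Then $H(b)\ll X^{-\eta/140}$, so $b$ is independent of $s$.

All the data attached to $(L,y)$ have height $X^{O(1)}$. By Noether's theorem, $\Delta_1$ remains an absolutely irreducible simple factor modulo all but $O(1)$ primes of norm in $[B,2B]$. For each such prime, the Lang--Weil estimate shows that a positive proportion of the $y$ give a root of $\Delta_1(y,\cdot)$ that is a simple root of $\Delta$. Averaging over the primes, $\gg M$ values of $y$ have such a root modulo $\gg B/\log B$ of them.

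By Lemma \ref{hit}(b), we may also assume that $\Delta_1(y,\cdot)$ has no root in $F$. In particular $b$ is not a root. Call a prime \emph{regular} for $(L,y)$ if $Q$ is unimodular, both $\{s,b\}$ and $\{s,s_\gamma\}$ are bases of $\Lambda$, and $b$ is not a root of $\Delta_1(y,\cdot)$ modulo the prime. The product of the other primes has norm $X^{O(1)}$. We conclude that $\Delta(s+jb)$, as a polynomial in $j$, has a simple root modulo $\gg B/\log B$ regular primes of norm in $[B,2B]$.

\subsection{Producing nonmaximal orders}

Let $\fP$ be a product of $k$ distinct such primes. There are $\gg PX^{-\epsilon}$ choices of $\fP$. Let $j$ run over the box of size $c/H(b)$, for a small constant $c$, and put $s'=s+jb$. We claim that $\gg X^{-\epsilon}P^{-2}/H(b)$ values of $j$ have all of the following properties:
\begin{enumerate}
\item[(i)] $s'$ is the spinor of an admissible marked $\cO_S$-order $(R',\xi')$ with the same normed spaces $V$, $E/V$ and $\cH_Q$;
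\item[(ii)] $L'=R'\otimes F$ is a primitive field;
\item[(iii)] $\Delta(s')$ has valuation $2$ at each $\p\mid\fP$, and its derivative in $j$ is a unit there.
\end{enumerate}

By Hensel's lemma, (iii) holds on a set of classes modulo $\fP^3$ of density $\gg P^{-2}$. Fix one such class. Put $z=\log X/\sqrt{\log\log X}$. Require $j$ to be divisible by all primes of norm at most $z$, and by a large fixed power of each prime in $S$. This costs a factor $X^{o(1)}$ and leaves a progression with at least $X^\kappa$ terms.

Property (i) now holds at $S$, at the primes of norm at most $z$, and at the regular primes. There are $O(\log X/\log z)$ other primes. By Proposition \ref{lattice}(c), each excludes a proportion $O(1/z)$ of the progression. The total proportion excluded is $o(1)$.

Finally, the Galois group of the algebra over $F(j)$ contains that of its specialization $L$, so it is primitive. Lemma \ref{hit}(a) then gives (ii) for almost all terms. This proves the claim.

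Call $(L,y,\fP,j)$ a \emph{configuration}, and give it weight $H(b)$. We have shown that
\begin{equation}\label{lower}
\text{total weight}\gg\mathcal NMP^{-1}X^{-\epsilon}.
\end{equation}

\subsection{Recovering the field}

\begin{lemma}\label{back}
The configurations with given $R'$ and $\fP$ have total weight $O(MB^{O(1)})$.
\end{lemma}

\begin{proof}
By (i), $H(\xi')\asymp H(\xi)$ and $E'^*/\xi'=V^*=E^*/\xi$. So $E'^*$ has a flag whose graded heights are the $u_iB^{O(1)}$ in some order. By \eqref{count}, the number of possible $\xi'$ up to scaling is $\ll B^{O(1)}u_2/u_1$ in case (A), and $\ll B^{O(1)}$ in case (B). Fix $\xi'$. This fixes the normed space $\cH_Q$ and the vector $s'$.

The line $\Lambda$ corresponds to a plane $U\subset W$ at $s$, and to a plane $U'\subset W'$ at $s'$. Here $\wedge^2W'$ is the tangent space modulo $s'$, with its norms divided by those of $\xi'$. We claim that $U\cong U'$ and $W/U\cong W'/U'$ as normed spaces.

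In the stabilizer of $\Lambda$ in $G$, let $N$ be the normal subgroup generated by the unipotent radical and the Levi factor $\SL(\Lambda)$. The stabilizer of $s$ in $N$ is unipotent, and is normal in the stabilizer of $(s,\Lambda)$. It therefore acts trivially on $U$ and $W/U$. So all elements of $N$ carrying $s$ to $s'$ induce the same maps on these two spaces. There is such an element over $F$. By Proposition \ref{lattice}(a), there is also one at each place that preserves the norm, up to a bounded factor at $S$. The claim follows.

Thus $W'$ has a flag through $U'$ with graded heights $w_iB^{O(1)}$. They occur in the order $1,2,3,4,5$ in case (A), and $4,5,1,2,3$ in case (B). Apply \eqref{count} to choose the first step of this flag, and then apply it in the quotient to choose the second. The number of possible $U'$ is $\ll B^{O(1)}$ in case (A), and $\ll MB^{O(1)}$ in case (B).

Now fix $\Lambda$. Since $H(b)$ is comparable to its least minimum, there are $O(1)$ possibilities for $Fb$. There are then $O(1/H(b))$ possibilities for $s=s'-jb$. Finally, $s$ and $\Lambda$ determine $L$, $y$ and $j$.
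\end{proof}

\subsection{Counting the orders that arise}

\begin{lemma}\label{few}
The number of pairs $(R',\fP)$ occurring in configurations is $O(X^{\vartheta+\epsilon}P^{-2})$.
\end{lemma}

\begin{proof}
Let $\p\mid\fP$. Since $j$ is a simple root of $\Delta$ modulo $\p$, the ring $R'/\p$ has a lift whose discriminant has valuation $1$. So it has one double point and is otherwise \'etale. By (iii), $L'$ is unramified at $\p$. Over the maximal unramified extension, after renumbering, $R'$ becomes $\{x:x_1\equiv x_2\bmod\p\}$. In particular, $L'$ has at most $15$ such local orders.

Write the index of $R'$ as $N\fP\cdot I$. By (i), $H(E')\asymp X^{1/2}$, so $D_{L'}\asymp X/(PI)^2$. Restrict $I$ to a dyadic range. By Lemma \ref{orders}, the number of choices for $L'$, together with the order away from $\fP$, is
\[
\ll X^\epsilon\bigl(X/(PI)^2\bigr)^\vartheta I^{2-\kappa_1}\le X^{\vartheta+\epsilon}P^{-2}I^{-\kappa_1}.
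\]
There are $O(P)$ choices for $\fP$, so we are done if $I\ge P^{1/\kappa_1}$. It suffices to show that for smaller $I$ the field $L'$ allows only $O(1)$ choices.

Let $\alpha$ and $\beta$ be the first vectors of reduced bases of $E$ and $T^*$ for the maximal order of $L'$. Then $H(\alpha)H(\beta)\ll D_{L'}^{1/10}D_{L'}^{-1/10}=1$. Let $\gamma'$ be the direction of $\Lambda$ at $s'$. By \eqref{room} and Proposition \ref{lattice}(d), with heights taken for the maximal order,
\[
H(\alpha)H(\xi')\cdot H(\beta)H(\gamma')\ll(PI)^{O(1)}X^{-\eta/70}=o(1).
\]
By the product formula, either $\xi'(\alpha)=0$ or $\beta(\gamma')=0$.

Return to $\p\mid\fP$. Scale $\xi'$ to be a marking of $R'$, and choose $\gamma'$ in $\widetilde T$ of $R'$ with $s_{\gamma'}=b$. In the coordinates above, $\xi_1'$, $\xi_2'$ and $\gamma'_{12}$ have valuation at least $-1$. The sum $\xi_1'+\xi_2'$ and the remaining coordinates are integral. By (iii) and \eqref{Cgamma}, $\sum\gamma'_{il}\xi'_l$ has valuation $-2$. So both $\xi'_1$ and $\gamma'_{12}$ have valuation exactly $-1$.

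If $\xi'(\alpha)=0$, it follows that $\alpha_1\equiv\alpha_2\pmod\p$. If $\beta(\gamma')=0$, it follows that $\beta_{12}\equiv0\pmod\p$. In both cases $\p$ divides
\[
\prod_{i\ne l}(\alpha_i-\alpha_l)\beta_{il}\in F.
\]
This number depends only on $L'$ and has height $X^{O(1)}$. It is nonzero by $2$-transitivity. Hence it has $O(1)$ prime factors of norm at least $B$.
\end{proof}

Combining \eqref{lower} with Lemmas \ref{back} and \ref{few} gives $\mathcal N\ll X^{\vartheta+\epsilon}B^{O(1)-k}$. Taking $k$ large proves Theorem \ref{cusp}.

\section{Counting in the main body}\label{sec:body}

\subsection{Averaging}

Put $Z=X^{-1/10+\eta}$. Let $\varphi_S$ be the product of the functions $\varphi_v$ of \S\ref{test} for $v\in S$, with $Q$ replaced by $Z^{-1/[F:\Q]}Q$ at the infinite places. This dilates the marking so that $H(\xi)\asymp Z$. Let $0\le\psi\le1$ be smooth and supported in $[1/2,3]$, with $\int\psi\asymp1$ and $\psi^{(r)}\ll_rX^{r\eta}$. Put $\Psi(D)=D^{-1/2}\psi(D/X)$.

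Let $\theta$ be a function on $\prod_{\p\notin S}\cY(\cO_\p)$, extended by zero, and put $\langle\theta\rangle=\int\theta\prod_{\p\notin S}|\Omega|_\p$. Note that $\langle1\rangle\asymp1$. For $Q$ nondegenerate over $F$ and $g\in\GL_4(\A)$, define
\[
\Theta(Q,g)=\sum_{y=(Q,s)\in\cY(F)}(\varphi_S\theta)(yg)\,\Psi\bigl(|\Delta(yg)|_\infty/|\det g|^2\bigr).
\]
Each nonzero term gives an admissible order $R$ in an \'etale algebra $L$. By the product formula, the argument of $\Psi$ is $D_L$ times the square of the index of $R$. On the support, $|\Delta(yg)|_\infty\asymp Z^{-2}$.

The element $g$ makes $V=F^4$ a normed space. The coordinates \eqref{coords} of the local forms $Qg_v$ make $\cH_Q$ a normed space, and give a point of $[\widetilde G]$. At infinite places we first undo the dilation, and then use a bounded basis in which the form is ${\rm diag}(1,1,-1,-1)$. At finite places of $S$ we use any bounded orthogonal basis.

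By \eqref{coords}, the determinant of the coordinates on $\cH_Q$ scales by $u^{-16}$ under $Q\mapsto uQ$, and by $\det(g)^{-4}$ under $g$. So on the support
\begin{equation}\label{covol}
H(V)=|\det g|^{-1}\asymp ZX^{1/2},\qquad H(\cH_Q)\asymp Z^{16}|\det g|^{-4}\asymp X^{20\eta}.
\end{equation}

Choose smooth cutoffs $\chi_1$ on $[\GL_4]$ and $\chi_2$ on $[\widetilde G]$, with values in $[0,1]$ and bounded derivatives, and invariant under the integral points at finite places. We take $\chi_1=1$ when the least minimum of $V$ is at least $1/Z$, and $\chi_2=1$ when the least minimum of $\cH_Q$ is at least $X^{-\eta}$. Each cutoff vanishes when its inequality fails by more than a constant factor. Define
\[
I(\theta)=\int_{[\GL_4]}\sum_Q\chi_1\chi_2\,\Theta(Q,g)\,dg,\qquad dg=\prod_vdg_v.
\]
Unfolding expresses $I(\theta)$ as a sum over isomorphism classes of marked orders.

\begin{lemma}\label{weight}
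An order in a primitive field contributes $O(Z^5)$ to $I(1)$. A primitive field outside the cusp, with the chosen completions at $S$, contributes
\[
d_F^{-5/2}Z^5\psi(D_L/X)(1+O(X^{-\kappa}))
\]
to $I(\prod_{\p\notin S}\varphi_\p)$.
\end{lemma}

\begin{proof}
If $\chi_1\ne0$, then $\xi$ and a reduced basis of $V^*$ give a flag in $E^*$ with all graded heights $O(Z)$. By \eqref{count}, the order has $O(Z^5X^{1/2})$ markings in the support. Each has weight $O(X^{-1/2})$.

Outside the cusp, \eqref{balanced} shows that the least minimum of $V$ is $\gg1/u_5$, so $\chi_1=1$. The space $\cH_Q$ is filtered with graded pieces $Fs$, $\xi\otimes\wedge^2W$ and $\xi^{\otimes2}\otimes\wedge^4W$. Their minima are $\gg1$ because $Zw_1w_2\gg1$. So $\chi_2=1$.

The contribution is thus $\Psi(D_L)\sum_\xi\prod_v\Phi_v(L,\xi)$, with the dilation at infinity. Here $\xi$ runs over boxes of sizes $Z/u_i\gg X^{3\eta/5}$, and avoids a locus of codimension $2$ at each $\p\notin S$. By Lemma \ref{sieve} and our normalization, the sum is $d_F^{-5/2}Z^5D_L^{1/2}(1+O(X^{-\kappa}))$.
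\end{proof}

\subsection{The main term}

Put
\[
\cM=d_F^{-5/2}Z^5\cdot\frac12\Res_{s=1}\zeta_F(s)\prod_{v\in S}m_v(\{L_v\})\cdot X\int_0^\infty\psi(u)\,du .
\]

\begin{theorem}\label{body}
Let $\eta$ be sufficiently small. Suppose that $|\theta|\le1$, that $\theta$ is defined modulo an ideal of norm at most $X^{4\eta}$, and that $\theta$ is invariant under scaling $s$ by units. Then
\[
I(\theta)=\cM\bigl(\langle\theta\rangle+O(X^{-\kappa}\langle|\theta|\rangle+X^{-2\eta})\bigr).
\]
\end{theorem}

\begin{proof}
We may assume $\theta\ge0$. In this proof $\kappa_0$ denotes a positive constant independent of $\eta$. Let $\overline\Theta(Q,g)$ be obtained from $\Theta$ by replacing the sum over $s$ with the integral for Tamagawa measure.

We first average over $[G]$. The groups $G$ and $\SL_5\ltimes\GG_a^{10}$ have Tamagawa number $1$. So unfolding, as in Siegel's mean value theorem \cite{Weil}, shows that the average of $\Theta$ is $\overline\Theta$. In the unfolded integral, $\cH_Q$ has graded pieces $Fs$, $\wedge^2W_s$ and $\wedge^4W_s$, where $W_s$ is distributed by Haar measure on $[\SL_5]$. By \eqref{covol}, the minima of $W_s$ have geometric mean $\asymp X^{\eta/2}$. If $\chi_2\ne1$, one of them is less than $1$, and this has probability $O(X^{-\kappa})$. So the average of $\chi_2\Theta$ is $\overline\Theta(1+O(X^{-\kappa}))$. By \eqref{covol} and reduction theory, the averages of $\chi_1$ over $[\SL_4]$ and of $\chi_2$ over $[G]$ are $1+O(X^{-\kappa})$.

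Since $\bH=\Spin(Q)$ fixes $Q$, we may replace the summand of $I(\theta)$ by its average over $g\mapsto hg$ with $h\in[\bH]$. Suppose that $K=F(\sqrt{\det Q})$ is a quadratic field extension with $D_K>X^{1/30}$. Proposition \ref{emv} applies to $X^{1/2}\chi_1\chi_2\Theta$ and to $\chi_1\chi_2$, with $N=X^{O(\eta)}$. The second application shows that the average of $\chi_1$ over $[\bH]$ is $1+O(X^{-\kappa})$. The first then shows that we may replace $\chi_1\chi_2\Theta$ by
\[
\chi_1\cdot\bigl(\overline\Theta\,(1+O(X^{-\kappa}))+O(X^{-1/2-\kappa_0+O(\eta)})\bigr).
\]

When $\chi_1(g)\ne0$, the ten entries of $Q$ in a reduced basis of $V$ run over boxes of size $X^{1/10+O(\eta)}$. There are $O(X^{1/30+\epsilon})$ excluded algebras $K=F(\sqrt m)$. Applying Lemma \ref{hit}(b) to $a^2-m\det Q$ for each of them shows that the excluded $Q$ form a proportion $O(X^{-\kappa_0})$. Both $\chi_2\Theta$ and $\overline\Theta$ are $O(X^{-1/2+O(\eta)})$, and $\cM\asymp X^{1/2+5\eta}$. So these $Q$ contribute $O(\cM X^{-\kappa_0+O(\eta)})$.

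At a prime $\p\notin S$ not involved in $\theta$, the local factor of $\overline\Theta$ is a constant times the indicator function of corank at most $1$. By Lemma \ref{sieve}, we may therefore replace the sum over $Q$ by an integral, with the same error. Since $g^*\Omega=\det(g)^3\Omega$, the result is
\[
\int_{[\GL_4]}\chi_1(g)\,|\det g|^{-3}\,d_F^{-21/2}\int_{\cY(\A)}(\varphi_S\theta)(y)\,\Psi\bigl(|\Delta(y)|_\infty/|\det g|^2\bigr)\,|\Omega|\,dg.
\]
Removing $\chi_1$ costs a factor $1+O(X^{-\kappa})$. As $\GL_4$ has Tamagawa number $1$, the image of $dg$ under $t=|\det g|$ is $d_F^8\Res_{s=1}\zeta_F(s)\,d^\times t$. Moreover
\[
\int_0^\infty t^{-3}\Psi(|\Delta|_\infty/t^2)\,d^\times t=\tfrac12|\Delta|_\infty^{-3/2}X\int_0^\infty\psi(u)\,du .
\]
By \S\ref{test}, the integrals at $S$ give $Z^5\prod_{v\in S}m_v(\{L_v\})$. The total is $\cM\langle\theta\rangle$. We finish by taking $\eta$ so small that $X^{-\kappa_0+O(\eta)}\le X^{-2\eta}$.
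\end{proof}

\subsection{The number of nongeneric elements is negligible}

Call a sextic algebra \emph{generic} if it is a field with group $S_6$.

\begin{lemma}\label{ngen}
The nongeneric algebras contribute $O(\cM X^{-\kappa})$ to $I(1)$.
\end{lemma}

\begin{proof}
A proper subgroup of $S_6$ misses some conjugacy class $\tau$. Let $1_\p$ be the indicator function of the \'etale rings with Frobenius class $\tau$, and let $\pi_\p$ be its mean. By Proposition \ref{jac}, $\pi_\p\gg1$. Let $\p$ run over the $n$ primes outside $S$ of norm at most $X^\eta$. The function $(\sum_\p(1_\p-\pi_\p))^2$ is $\gg n^2$ on algebras whose group misses $\tau$. Expanding the square and applying Theorem \ref{body} to each term, its $I$ is $O(\cM(n+n^2X^{-\kappa}))$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We first show that $\vartheta=1$. We have $\prod\varphi_\p\ll1$ and $I(1)\ll Z^5X$. By Lemma \ref{weight}, summed over the finitely many choices of $(L_v)_{v\in S}$, there are $O(X)$ primitive fields outside the cusp. Theorem \ref{cusp} now gives $\vartheta\le\max(1,\vartheta-\kappa)$, so $\vartheta=1$. Hence the cusp contains $O(X^{1-\kappa})$ fields. Together with Lemmas \ref{weight} and \ref{ngen}, this proves the last assertion of Theorem \ref{main}.

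Next we sieve. Suppose $N\n\le X^\eta$. Let $1_\Sigma$ be the indicator function of the rings that are maximal, with algebra in $\Sigma_\p$, at each $\p\mid\n$ outside $S$. It is defined modulo $\n^2$. Put
\[
\theta=1_\Sigma\prod_{\p\notin S}\varphi_\p=\sum_{\q\text{ squarefree}}\theta_\q,\qquad\theta_\q=1_\Sigma\prod_{\p\mid\q}(\varphi_\p-1).
\]
By Lemma \ref{orders}, $\langle|\theta_\q|\rangle\ll N\q^{-2+\epsilon}$. At every order that occurs, $\sum_\q|\theta_\q|\ll X^\epsilon$ by the divisor bound. Write $I^{\rm gen}$ for the contribution of the generic algebras. Theorem \ref{body} and Lemma \ref{ngen} give
\[
\sum_{N\q\le X^\eta}I^{\rm gen}(\theta_\q)=\cM\bigl(\langle\theta\rangle+O(X^{-\kappa})\bigr).
\]

Consider the terms with $N\q>X^\eta$. At an order of index at most $X^{\eta/2}$, their absolute values sum to $O(X^{-\eta/2+\epsilon})$. This is because $\varphi_\p-1\ll N\p^{-2}$ wherever the order is maximal. Since $\vartheta=1$, Lemma \ref{orders} shows that the orders of larger index number at most
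\[
\ll\sum_{J>X^{\eta/2}\text{ dyadic}}X^\epsilon(X/J^2)J^{2-\kappa_1}\ll X^{1-\kappa}.
\]
Each contributes $O(Z^5X^\epsilon)$ by Lemma \ref{weight}. Hence $I^{\rm gen}(\theta)=\cM(\langle\theta\rangle+O(X^{-\kappa}))$.

By \S\ref{test}, $\langle\theta\rangle=\prod_{\p\notin S}m_\p(\Sigma_\p)$. Now evaluate $I^{\rm gen}(\theta)$ using Lemma \ref{weight} and the bound on the cusp, and sum over $L_v\in\Sigma_v$ for $v\in S$. We obtain
\[
\sum_L\psi(D_L/X)=\frac12\Res_{s=1}\zeta_F(s)\prod_vm_v(\Sigma_v)\cdot X\int_0^\infty\psi(u)\,du+O(X^{1-\kappa}),
\]
where $L$ runs over the generic fields satisfying $\Sigma$.

Take $\psi$ to approximate the indicator function of $(1,2]$ from above and from below, with error $O(X^{-\eta})$ in $L^1$. Sum over the dyadic ranges between $X^{1/2}$ and $X$. The smaller fields number $O(X^{1/2+\epsilon})$. This proves Theorem \ref{local} when $N\n\le X^{\eta/2}$. For larger $\n$, it follows from $\vartheta=1$ once $\delta<\eta/2$.

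When there are no conditions, the mass formulas \cite{Bmass}, \cite[\S2.2]{BSW} give $m_v=76/720$ at real places and $m_v=1/720$ at complex places. With $x=1/N\p$, they also give
\[
m_\p=(1-x)(1+x+2x^2+3x^3+3x^4+x^5)=1+x^2+x^3-2x^5-x^6.
\]
This proves Theorem \ref{main}.

Finally, on the support of $\varphi_S\theta$ we have $|\Delta(yg)|_\p=|\Disc L_\p|_\p$ at every finite prime. So the Steinitz class of $L$ is the ideal class of $\det g$. Restricting $\det g$ to one class divides $\cM$ by the class number and changes nothing else in the argument. This gives the first assertion of Theorem \ref{equi}. The second follows from Theorem \ref{local}, since the automorphism group of an unramified algebra is the centralizer of its Frobenius element.

\appendix
\section{Appendix: Equidistribution with varying level}

Put $\bG=\SL_4\times G$ and $\widetilde{\bG}=\GL_4\times\widetilde G$. Say that a function $f$ on $[\widetilde{\bG}]$ has \emph{complexity at most $N$} if the following hold:
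\begin{itemize}
\item for some positive integer $n\le N$, it is invariant under the elements of $\bG(\widehat{\cO})$ whose second component is scalar modulo $n$;
\item on its support, the ratio of the extreme minima of each of the two normed spaces is at most $N$;
\item its derivatives of order $r\ge0$ along $\bG(F_\infty)$ are $O_r(N^{r+1})$.
\end{itemize}
For a nondegenerate $Q$ over $F$, the group $\bH=\Spin(Q)$ maps to $\bG$ through its actions on $V$ and on $(\cH_Q,Y_Q)$. Let $H_0\subset\bG(F_\infty)$ be the image of $\bH(F_\infty)$ for the form ${\rm diag}(1,1,-1,-1)$.

\begin{proposition}\label{emv}
Suppose that $K=F(\sqrt{\det Q})\neq F$, and that $x\in\widetilde{\bG}(\A)$ conjugates the image of $\bH(F_\infty)$ to $H_0$. If $f$ has complexity at most $N$, then, for probability measures,
\[
\int_{[\bH]}f(hx)\,dh=\int_{[\bG]}f(gx)\,dg+O(N^{O(1)}D_K^{-\kappa}).
\]
All constants depend only on $F$.
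\end{proposition}

We use the following result \cite[Theorem 1.3]{EMV}. Let $\Gamma$ be a congruence lattice in the real points $\mathcal G$ of a semisimple $\Q$-group. Let $H_0\subset\mathcal G$ be connected and semisimple, without compact factors and with finite centralizer. Let $\mu$ be the probability measure on a closed orbit $x_0H_0$. Then for every $Y\ge Y_0(\Gamma,\mathcal G,H_0)$ there is a subgroup $J\supset H_0$ such that $x_0J$ is closed of volume at most $Y$, and
\begin{equation}\label{EMV}
|\mu(f)-\mu_{x_0J}(f)|\le Y^{-\kappa}\mathcal S(f)\qquad\text{for all }f\in C_c^\infty(\Gamma\backslash\mathcal G).
\end{equation}
Here $\mathcal S$ is a fixed Sobolev norm. It is also shown in \cite{EMV} that there are finitely many intermediate groups $J$, all semisimple, and that closed $H_0$-orbits put uniformly small mass outside large compact sets. No such $J$ has a compact factor, as that factor would centralize $H_0$.

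\begin{proof}[Proof of Proposition \ref{emv}]
By the finiteness of the class number, we can write $x=\gamma ga$ with $\gamma\in\widetilde{\bG}(F)$ and $g\in\bG(\A)$. Here $a$ is the product of an element of a fixed finite set, a central element at infinity, and an element of $\widetilde{\bG}(\widehat{\cO})$. Absorb $a$ into $f$, and conjugate $\bH$ by $\gamma$. We may then assume that $x\in\bG(\A)$, provided we allow finitely many groups $H_0$.

\emph{Encoding the level.} Put $G_\infty=\bG(F_\infty)$ and $\Gamma=\bG(\cO)$. The root vectors $X_\alpha$ of $G$ have square zero on $\cH_0$ and generate its endomorphism ring. Let $\gamma_1=1$, and let $\gamma_2,\dots,\gamma_r$ be the elements $1\pm X_\alpha/2n$. Put $\Gamma_i=\gamma_i\Gamma\gamma_i^{-1}$ and $\Gamma'=\bigcap\Gamma_i$. An element of $\Gamma'$ commutes with every $X_\alpha$ modulo $n$, so its second component is scalar modulo $n$.

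By strong approximation for $\bG$, we may regard $f$ as a function on $\Gamma'\backslash G_\infty$. By strong approximation for $\bH$, the measure on $[\bH]x$ becomes the measure $\mu$ on a single closed $H_0$-orbit. Embed $\Gamma'\backslash G_\infty$ diagonally in
\[
\prod_i\Gamma_i\backslash G_\infty\cong(\Gamma\backslash G_\infty)^r.
\]
The space on the right does not depend on $n$.

The sets $\Gamma\Gamma_i\Gamma$ have denominators $N^{O(1)}$. Points in the support of $f$ have representatives in $\Gamma g_0$ with $\|g_0\|\le N^{O(1)}$. It follows that there is an $\varepsilon=N^{-O(1)}$ with the following property. If $z$ lies in this region and $u_2,\dots,u_r$ are within $\varepsilon$ of $1$, then the point $(z,zu_2,\dots,zu_r)$ has no other expression of this form. We extend $f$ to the product by multiplying it by bump functions of width $\varepsilon^2$ in the $u_i$. The extension has Sobolev norm $N^{O(1)}$.

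\emph{Intermediate groups.} Over $\C$ we have $\bH=\SL_2\times\SL_2$. Denote its irreducible representations by pairs of dimensions. The quadrics \eqref{ten} span the representation of Weyl tensors, which is $(5,1)\oplus(1,5)$. Hence
\[
\mathfrak{sl}_4=\mathfrak h\oplus(3,3),\qquad\mathfrak{so}_{10}=\mathfrak h\oplus\bigl((7,1)\oplus(1,7)\bigr)\oplus(5,5).
\]
No trivial summand occurs, so the diagonal $H_0$ has finite centralizer in $G_\infty^r$. We apply \eqref{EMV} in the product with $Y=D_K^{1/4}$. We may assume that $D_K$ exceeds a large power of $2N$, as otherwise the assertion is trivial.

We claim that the identity component $J^\circ$ lies in the diagonal. If not, then since there are finitely many $J$, it contains an element $u$ within $\varepsilon/10$ of $1$ and at distance $\gg\varepsilon$ from the diagonal. Choose a fixed $f_1\in C_c^\infty(\Gamma\backslash G_\infty)$ with $\mu(f_1)\ge1$, and extend it as above. Its translate by $u$ vanishes on the diagonal orbit, but has the same integral for $\mu_{x_0J}$. This contradicts \eqref{EMV}.

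By the Borel density theorem, $J^\circ$ comes from a $\Q$-subgroup of ${\rm Res}_{F/\Q}\bG$ containing a rational conjugate of the image of ${\rm Res}_{F/\Q}\bH$. The Galois group of $K/F$ exchanges the two factors of $\bH$. So after restriction of scalars, the two displayed summands of $\mathfrak{sl}_4$ are irreducible and non-isomorphic over $\Q$, as are the three of $\mathfrak{so}_{10}$. The summand $(5,5)$ generates $\mathfrak{so}_{10}$. Therefore each projection of our subgroup is either surjective, or is isogenous to the restriction of scalars from $K$ of a group of type $A_1$ or $B_2$.

In the second case, the covolume bound of Borel--Prasad (\cite{BP}; see \cite[\S2]{Bel}) applies. It shows that an arithmetic lattice of either type defined over $K$ has covolume $\gg d_K^{3/2}/h_K\gg D_K^{1/2}$, where $d_K$ and $h_K$ are the absolute discriminant and class number of $K$. Lattices in any remaining factors have covolume $\gg1$, by the theorem of Kazhdan--Margulis. Then $x_0J$ would have volume $\gg D_K^{1/2}$, which contradicts the choice of $Y$.

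So both projections are surjective. The two factors of $\bG$ are not isogenous, and hence $J^\circ$ is the whole diagonal. The orbit $x_0J$ is then a union of boundedly many diagonal orbits, which are translates of ours by central elements of $G_\infty^r$. Their measures are $G_\infty$-invariant, and so their traces on our orbit and its thin neighborhood are Haar. More precisely, shrinking $\varepsilon$ by a further power of $N$ separates these translates from our orbit by the same denominator bound. Thus $\mu_{x_0J}(f)=c\int_{[\bG]}f$ for a constant $c$, the reciprocal of the number of translates. Testing \eqref{EMV} on a fixed cutoff whose $\mu$-integral exceeds $3/4$ gives $c=1$. Now \eqref{EMV} is the assertion.
\end{proof}

\end{document}
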